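\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{Non-lacunarity of half-integral weight modular forms mod $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Modular forms of half-integral weight are expected to have a positive proportion of non-zero coefficients modulo an odd prime, unless they are congruent to theta series. We prove this modulo $3$ in Kohnen's plus space of level $4$, in every weight, for all holomorphic forms whose reduction is not confined to the $3$-adic square class that carries the theta series. We also find a set of discriminants of positive density for which the twisted central $L$-value is non-zero for every level one cuspidal eigenform with the appropriate sign.
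\end{abstract}

\maketitle

\section{Introduction}

\noindent Fix a number field with ring of integers $\cO$ and a prime $\lambda$ of $\cO$ dividing $3$, and put $\F=\cO/\lambda$. A series $\sum a_nq^n$ over $\cO$ is \emph{lacunary} modulo an ideal if only $o(X)$ of the $a_n$ with $n\le X$ lie outside that ideal. Holomorphic modular forms of integral weight are always lacunary \cite{Serre}. In half-integral weight, Bella\"iche, Green and Soundararajan \cite{BGS} showed that a form which is non-zero modulo an odd prime has $\gg\sqrt X/\log\log X$ non-zero coefficients up to $X$. They suggested that the truth is $\gg X$ unless the form is congruent to a unary theta series; see also \cite{BDO}. We establish this order of magnitude for forms of arbitrary weight.

By a \emph{plus form} of weight $k+\frac12$ we mean a weakly holomorphic modular form $\sum a_nq^n$ of that weight on $\Gamma_0(4)$ with $a_n=0$ whenever $(-1)^kn\equiv2,3\pmod4$. Let $\theta=\sum_{n\in\Z}q^{n^2}$. For every large $k$ there is a plus form congruent mod $3$ to $\theta(z)$ or $\theta(3z)$, according as $k$ is even or odd. The non-zero exponents of its reduction lie in the class of $3^k$ in $\Q_3^\times/\Q_3^{\times2}$. Our theorem concerns the other three classes.

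\begin{theorem}\label{main}
Let $f=\sum a_nq^n$ be a plus form of weight $k+\frac12$ with coefficients in $\cO$. Let $C$ be a square class of $\Q_3^\times$ other than that of $3^k$. Suppose that $a_n\not\equiv0\pmod\lambda$ for some positive $n\in C$, but for no negative $n\in C$. Then
$$\#\{1\le n\le X:\ n\in C,\ a_n\not\equiv0\pmod\lambda\}\gg_f X.$$
\end{theorem}

We illustrate the theorem and its proof with three examples.

\begin{example}
A holomorphic plus form is non-lacunary mod $\lambda$ as soon as it has one non-zero coefficient mod $\lambda$ with $n\equiv2\pmod 3$. When $k$ is odd, one with $3\nmid n$ suffices. The earlier results of this strength that we know of concern particular forms which are congruent to class number series, so that the Davenport--Heilbronn theorem \cite{DH} applies directly. See James \cite{James}, Vatsal \cite{Vatsal} and Kohnen \cite{K99}.
\end{example}

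\begin{example}\label{powers}
Every non-zero cuspidal plus form over $\cO$ is non-lacunary modulo some power of $\lambda$; no condition on square classes is needed here. By contrast, Kim \cite{Kim} has shown that such forms, when their coefficients are in $\Z$, are lacunary modulo every power of $2$.
\end{example}

\begin{example}\label{twists}
Call a fundamental discriminant $D\equiv2\pmod3$ \emph{good} if either $D>0$ and $3\nmid h(-3D)$, or $D<0$, $11\nmid D$ and $3\nmid h(D)$. The good discriminants of each sign have positive lower density. If $D$ is good, then
$$L(F\otimes\chi_D,k)\neq0$$
for every cuspidal eigenform $F$ of level one and weight $2k$ with $(-1)^kD>0$. Jin \cite{Jin} recently proved that $L(F,k)\ne0$ for all even $k$, and treated three fixed twists of each sign. The paper \cite{PII}, which uses the Shimura lift mod $2$, treats a family including $D=1$ and the primes $D\equiv5\pmod 8$. We are not aware of an earlier set of positive density that works in all weights.
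\end{example}

The idea of the proof is that Hecke operators carry any form as in Theorem~\ref{main} to one of three series, whose coefficients are governed by cubic fields. In integral weight the analogous step is immediate, because $a_n(f)=a_1(T_nf)$. In half-integral weight the Hecke operators only relate indices whose ratio is a square. We show that $3$-adically there is nevertheless such an identity.

Embed $\overline\Q$ in $\overline\Q_3$ compatibly with $\lambda$, and normalize the valuation by $v(3)=1$. Let $S^+_{k+1/2}$ be the space of cuspidal plus forms over $\overline\Q_3$. Kohnen's Hecke operators are given, for $(-1)^kn\equiv0,1\pmod4$, by
\begin{equation}\label{hecke}
a_n(T(p^2)f)=a_{p^2n}(f)+\Big(\frac{(-1)^kn}{p}\Big)p^{k-1}a_n(f)+p^{2k-1}a_{n/p^2}(f).
\end{equation}
They make $S^+_{k+1/2}$ isomorphic to the Hecke module of level one cusp forms of weight $2k$ \cite{K80}. Put
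$$x=2^{1-k}T(4),\qquad y=7^{1-k}T(49)+1.$$

\begin{theorem}\label{qexp}
The operators $x,y$ are topologically nilpotent. Let $D_0\in\{1,5,-4,-11\}$. For each integer $D\equiv0,1\pmod4$ with $DD_0>0$ and $D\equiv D_0\pmod3$, there is a power series $t_D$ in two variables over $\Z_3$ with the following properties.
\begin{enumerate}
\item[(i)] For all $k$ with $(-1)^kD_0>0$ and all $f\in S^+_{k+1/2}$,
$$a_{|D|}(f)=(D/D_0)^{(k-1)/2}\,a_{|D_0|}\big(t_D(x,y)f\big),$$
the square root being taken in $1+3\Z_3$. If $f$ is an eigenform, then $a_{|D_0|}(f)\ne0$.
\item[(ii)] If $D_0\ne1$, then $t_D$ is a unit for $\gg X$ of the fundamental $D$ with $|D|\le X$. In particular it is a unit for every good $D$.
\end{enumerate}
\end{theorem}

Coefficients of half-integral weight forms have been interpolated in ordinary and finite slope families by Stevens \cite{Stevens} and Ramsey \cite{Ramsey}. Theorem~\ref{qexp} has no slope condition, and it is integral. Jin's $2$-adic comparison of ratios of central values with Hecke eigenvalues \cite{Jin} is a close relative. The choice of the primes $2$ and $7$ comes from Medvedovsky's description \cite{Med} of the Hecke algebra mod $3$, which follows Nicolas and Serre \cite{NS}. Our proof uses completed homology \cite{CE} and its graded module over the Iwasawa algebra, a tool we take from \cite{Lazard,BHHMS}.

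Theorem~\ref{main} does not settle the whole expectation of \cite{BGS}. In the fourth square class we prove only that the lacunary forms lie in a single chain (Section~\ref{last}). We say nothing about other primes or levels, nor about the partition function. For the parity of the latter, Wang \cite{Wang} has recently reached $X^{3/4-o(1)}$.

\section{Deduction of Theorem~\ref{main} from Theorem~\ref{qexp}}

\subsection{A preliminary lemma}
Let $V_k\subset\F((q))$ be the set of reductions of plus forms over $\cO$ of all weights $k'+\frac12$ with $k'\equiv k\pmod2$. Write $U_3\sum a_nq^n=\sum a_{3n}q^n$.

\begin{lemma}\label{red}
The set $V_k$ is a vector space, stable under restricting the exponents to a residue class mod $3$, and $U_3V_k\subset V_{k+1}$. Every element of $V_k\cap q\F[[q]]$ is the reduction of a cuspidal plus form over $\cO$ of some weight $k'+\frac12$ with $k'\equiv k\pmod 2$.
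\end{lemma}

\begin{proof}
Let $\Phi=\sum_{n\text{ odd}}\sigma(n)q^n$ and $\Psi=\theta^4-16\Phi$. We have $t:=\Delta(4z)=\theta^4\Phi^4\Psi$. The forms
$$\theta,\qquad\delta=\theta\Phi\Psi(\theta^4-2\Phi),\qquad \kappa=\theta^3(\theta^4-14\Phi),\qquad\phi=\theta^3\Phi^3\Psi$$
are the standard plus forms with $k=0,6,3,9$. Their leading terms are $1,q,1,q^3$, and $\delta,\phi$ are cuspidal.

After multiplication by powers of $t$, $E_4(4z)$ and $E_6(4z)$, any plus form becomes holomorphic with $k=12m+6$ or $12m+9$. The space of such forms has dimension $2m+2$ \cite{K80}. It therefore has a triangular basis consisting of $t^i\theta,t^i\delta$, respectively $t^i\kappa,t^i\phi$, for $0\le i\le m$, each multiplied by a power of $E_6(4z)$. Since $E_4\equiv E_6\equiv1\pmod3$, the set $V_k$ is the span of the reductions of these series with $i\in\Z$. Their leading exponents are distinct, which gives the last assertion.

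Now work mod $3$, where $\theta^4+16\Phi=2E_2(2z)-E_2(z)$ becomes $1$. With $w=\theta-\theta^5$ we find
$$\delta=\theta^9-\theta,\quad \kappa=\theta^3,\quad t=\delta w^3,\quad\phi=\delta w^2=t\theta^3+\delta^3,\quad\phi^3=t^2\delta.$$
Hence $V_0$ is spanned by the $t^i\theta^9,t^i\delta$, and $V_1$ by the $t^i\theta^3,t^i\delta^3$. Both $\delta$ and $t$ are supported on $n\equiv1\pmod3$, so each of these series is supported on one class mod $3$. Those supported on multiples of $3$ are the cubes of $t^i\theta^3,t^i\phi$ and of $t^i\theta,t^i\delta$ respectively. The lemma follows.
\end{proof}

\subsection{Cusp forms}

\begin{lemma}\label{socle}
Let $f\in S^+_{k+1/2}$ have coefficients in $\cO$, and let $D_0\in\{5,-4,-11\}$ have sign $(-1)^k$. Suppose that the $a_n(f)$ with $n\equiv|D_0|\pmod3$ are not all zero, and let $\lambda^m$ be the largest power of $\lambda$ dividing them all. Then $\gg X$ of those with $n\le X$ are not divisible by $\lambda^{m+1}$.
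\end{lemma}

\begin{proof}
Write $g\sim0$ if $\lambda^{m+1}\mid a_n(g)$ for all $n\equiv|D_0|\pmod3$. By \eqref{hecke}, $x$ and $y$ preserve this property, and likewise with $\lambda^m$ in place of $\lambda^{m+1}$. They are topologically nilpotent, so we may choose $g=x^iy^jf\not\sim0$ with $i+j$ maximal. Then $xg\sim0$ and $yg\sim0$, and Theorem~\ref{qexp}(i) gives
$$a_{|D|}(g)\equiv t_D(0,0)\,a_{|D_0|}(g)\pmod{\lambda^{m+1}}$$
for all $D$ as in that theorem. As $g\not\sim0$, we have $\lambda^{m+1}\nmid a_{|D_0|}(g)$. Therefore $\lambda^{m+1}\nmid a_{|D|}(g)$ whenever $t_D$ is a unit.

For fundamental $D$, the coefficient $a_{|D|}(g)$ is an integral combination of the $a_{4^r49^s|D|}(f)$ with $0\le r\le i$ and $0\le s\le j$. One of these is not divisible by $\lambda^{m+1}$, and Theorem~\ref{qexp}(ii) completes the proof.
\end{proof}

\subsection{The general case}
Let $f$ be as in Theorem~\ref{main}. Choose a positive $3^en_0\in C$, with $3\nmid n_0$, at which the coefficient is non-zero mod $\lambda$. By Lemma~\ref{red} and the hypothesis on negative indices, the non-zero series
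$$\sum_{n\equiv n_0\ (3)}a_{3^en}q^n\pmod\lambda$$
is the reduction of a cuspidal plus form of weight $k'+\frac12$ with $k'\equiv k+e\pmod2$. Since $3^{k+e}n_0$ is not a square in $\Q_3$, either $k'$ is odd or $n_0\equiv2\pmod3$. Thus Lemma~\ref{socle} applies with $m=0$, and Theorem~\ref{main} follows.

For Example~\ref{powers}, suppose that a non-zero cusp form had $a_n=0$ for all $n\equiv2\pmod3$. The operators $T(p^2)$ with $p\ne3$ preserve this property and separate the eigenforms. So some eigenform would have the property, contrary to Theorem~\ref{qexp}(i). Hence Lemma~\ref{socle} applies.

For Example~\ref{twists}, Theorem~\ref{qexp} shows that $a_{|D|}(f)\neq0$ for every eigenform $f$ when $D$ is good. By \cite{KZ}, $|a_{|D|}(f)|^2$ is a non-zero multiple of $L(F\otimes\chi_D,k)$, where $F$ corresponds to $f$.

\section{Proof of Theorem~\ref{qexp}}

\noindent The coefficients of an eigenform are sums of integrals over closed geodesics. We shall place these sums, for all weights of a given parity, in a single Hecke module, and show that this module is cyclic.

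\subsection{Completed homology}
Put $G=\PGL_2(\Z_3)$, $\Gamma=\PGL_2(\Z)$ and $\Gamma^+=\PSL_2(\Z)$. Let $\sgn(g)=(\frac{\det g}{3})$, and let $G_j\subset G$ be the kernel of reduction mod $3^j$. The group $\Gamma$ is dense in $G$, and $\Gamma\cap G_1=\Gamma(3)$ is free on three generators $\gamma_1,\gamma_2,\gamma_3$. Their images form a basis of $\fg=G_1/G_2\cong\mathfrak{sl}_2(\F_3)$.

Let $\Lambda=\Z_3[[G_1]]$, with augmentation ideal $I$ and maximal ideal $\fn=(3,I)$. Let $\fm$ be the maximal ideal of $\Lambda/3$. Since $G_1$ is uniform, the $\fm$-adic graded ring of $\Lambda/3$ is
$$S=\operatorname{Sym}\fg=\F_3[\xi_1,\xi_2,\xi_3]$$
\cite[Theorem 7.24]{DDMS}. Here we take for $\xi_1,\xi_2,\xi_3$ the matrices
$\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}1&-1\\-1&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
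In this basis $G/G_1\cong\mathfrak S_4$ acts by the signed permutation matrices of determinant $1$, and the non-zero nilpotent elements of $\fg$ are $\pm\xi_1\pm\xi_2\pm\xi_3$. We write $\xi=(\xi_1,\xi_2,\xi_3)$, and use the usual dot and cross products on $S^3=S\otimes\fg$.

Let $H=H_1(\Gamma,\Z_3[[G]])$, where $\Gamma$ acts by right translation. It carries a left action of $G$, commuting with the Hecke operators $T_p$ for $p\neq3$. By Shapiro's lemma,
$$H=H_1(\Gamma(3),\Lambda)=\Big\{(\lambda_i)\in\Lambda^3:\ \sum\lambda_i(\gamma_i-1)=0\Big\}.$$
Filter $\bar H=H/3H$ by placing $\fm^{n-1}\bar H/\fm^n\bar H$ in degree $n$.

\begin{lemma}\label{koszul}
The coordinates of any element of $H$ lie in $\fn$. There are $S$-linear $\mathfrak S_4$-equivariant isomorphisms
$$\gr\bar H\cong\{u\in S^3:\xi\cdot u=0\}\cong S^3/S\xi,$$
the generators of the last module being in degree $1$.
\end{lemma}

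\begin{proof}
We have $\Lambda^3/H\cong I$, which is torsion-free. So $\bar H$ is the kernel of $(\Lambda/3)^3\to\fm$. This map sends $(\fm^n)^{\oplus3}$ onto $\fm^{n+1}$. For the induced filtration, $\gr\bar H$ is therefore the kernel of $S\otimes\fg\to S$.

By exactness of the Koszul complex, $u\mapsto\xi\times u$ identifies $S^3/S\xi$ with this kernel. In particular the kernel vanishes in degree $0$ and is generated in degree $1$. By completeness, the induced filtration is thus the one defined above. Finally, $\Gamma$ acts on $H_1(\Gamma(3),\Lambda)$ by conjugation on both $\Gamma(3)$ and $\Lambda$, which gives the equivariance.
\end{proof}

Let $W$ be a continuous finite-dimensional representation of $G$ over a finite extension of $\Q_3$. The cap product gives a Hecke-equivariant map
\begin{equation}\label{cap}
H^1(\Gamma,W)\longrightarrow\Hom_G(H,W),\qquad c\longmapsto\Big((\lambda_i)\mapsto\sum\lambda_ic(\gamma_i)\Big).
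\end{equation}
This map is injective. Indeed, if $c$ maps to zero, we obtain a $\Lambda$-linear map $I\to W$, and hence a continuous cocycle on $G_1$ extending $c|_{\Gamma(3)}$. But $H^1_{\rm cts}(G_1,W)=0$ by Lazard's comparison theorem \cite{Lazard}, the Lie algebra being semisimple. We shall also use the decomposition
\begin{equation}\label{pm}
H^1(\Gamma^+,W)=H^1(\Gamma,W)\oplus H^1(\Gamma,W\otimes\sgn).
\end{equation}
It respects $T_7$, and respects $T_2$ up to a sign on the second summand.

Take $W$ to be induced from the subgroup of matrices that are diagonal mod $3^j$. That subgroup meets $\Gamma^+$ in a conjugate of $\Gamma_0(9^j)$. Hence a weight $2$ eigenform on $\Gamma_0(9^j)$, with eigenvalues $\alpha_p$, yields a non-zero $G$-map $h$ from $H$ to a representation of $G/G_j$, satisfying $hT_2=\pm\alpha_2h$ and $hT_7=\alpha_7h$.

\begin{lemma}\label{val}
Let $j\ge2$ and let $h$ be such a map. If $\alpha\,h(H)\subset(3,I^d)h(H)$ for a scalar $\alpha$, then $v(\alpha)\ge\min\big(1,d/(2\cdot3^{j-2})\big)$.
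\end{lemma}

\begin{proof}
Put $\rho=1/(2\cdot3^{j-2})$ and $b_i=\gamma_i-1$. Every element of $\Lambda$ is uniquely a series $\sum c_{\mathbf m}b_1^{m_1}b_2^{m_2}b_3^{m_3}$. The norm $\sup|c_{\mathbf m}|3^{-\rho(m_1+m_2+m_3)}$ is submultiplicative \cite[\S4]{ST}.

On the target of $h$, the element $\gamma_i$ has order dividing $3^{j-1}$, so $b_i^m$ has operator norm $\ll3^{-\rho m}$. Hence the operator norm of any element of $\Lambda$ is at most a constant times the norm above. From $\alpha^nh(H)\subset(3,I^d)^nh(H)$ we get $|\alpha|^n\ll3^{-n\min(1,\rho d)}$. Now let $n\to\infty$.
\end{proof}

\subsection{The leading terms of two Hecke operators}
The \emph{order} of an endomorphism of a filtered module is the amount by which it raises the filtration. Its \emph{symbol} is the induced non-zero map on the graded module. The symbols of Hecke operators on $\bar H$ are $S$-linear and $\mathfrak S_4$-equivariant. Define
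$$Ju=\xi\times u,\qquad p_2=\xi\cdot\xi,\qquad p_4=\xi_1^2\xi_2^2+\xi_2^2\xi_3^2+\xi_3^2\xi_1^2.$$
On $\gr\bar H$ we have $J^2=-p_2$, so $J$ is injective.

\begin{proposition}\label{symbols}
On $\bar H$, the symbol of $T_2$ is $\pm J$. There is a polynomial $P$ over $\Z$, with $P(3)=8$, such that $T'=T_7-P(T_2)$ has symbol $\pm p_4$.
\end{proposition}

\begin{proof}
\emph{Step 1: the operator $T_2$.} Let $\chi$ be a cubic character mod $9$. There is an Eisenstein series of weight $2$ on $\Gamma_0(81)$ with $\alpha_2=\chi(2)+2\bar\chi(2)$, which has valuation $\frac12$. If $T_2$ had order $0$, it would act by a non-zero scalar on $\bar H/\fm\bar H\cong\fg$. It would then be surjective on $H$, and $\alpha_2$ would be a unit. Lemma~\ref{val} with $j=2$ rules out order at least $2$. So the order is $1$.

Let $e_1,e_2,e_3$ be the standard generators of $S^3/S\xi$. Equivariance under sign changes forces the symbol to send $e_1$ to $a\xi_3e_2+b\xi_2e_3$. The quarter turn about the first axis gives $b=-a$. Hence the symbol is $\pm J$.

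\emph{Step 2: the cokernel of $T_2$.} Put $\bar C=\bar H/T_2\bar H$ and $A=S/(p_2)$. Since $J$ is injective,
$$\gr\bar C=S^3/(S\xi+\xi\times S^3).$$
The map $u\mapsto\xi\cdot u$ identifies this with the ideal $A_+$ of elements of positive degree. As $A$ is a normal domain, every equivariant endomorphism of $A_+$ is multiplication by an $\mathfrak S_4$-invariant element of $A$. Let $d\le\infty$ be the order of $T_7+1$ on $\bar C$. We claim that $d\le5$.

The form $f_0=\eta(3z)^2\eta(9z)^2$ of level $27$ has $\alpha_2=0$ and $\alpha_7=-1$. It comes from the Hecke character $(\beta)\mapsto\beta$, for $\beta\equiv1\pmod3$, of $\Q(\omega)$, where $\omega=e^{2\pi i/3}$. The ring class group of conductor $27$ is cyclic of order $9$, generated by the prime $\pi=1+3\omega$ of norm $7$. Twisting by a faithful character of this group gives an eigenform on $\Gamma_0(3^7)$ with $\alpha_2=0$ and $\alpha_7=\pi\zeta+\bar\pi\bar\zeta$, where $\zeta$ has order $9$. Then $\alpha_7+1\equiv\zeta+\bar\zeta-2\pmod3$ has valuation $\frac13$. Lemma~\ref{val} with $j=4$ gives $d\le6$.

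Suppose that $d=6$. The elements of $A$ of degree $6$ fixed by the sign changes are the cubic forms in $\xi_1^2$ and $l=\xi_2^2-\xi_1^2$. A $3$-cycle fixes $l$ and sends $\xi_1^2$ to $\xi_1^2+l$. Its fixed cubic forms are therefore spanned by $l^3$ and $(\xi_1\xi_2\xi_3)^2$. A transposition negates $l$, so the symbol of $T_7+1$ on $\bar C$ is $\pm(\xi_1\xi_2\xi_3)^2$.

Let $\nu=\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$. The symbol of $\nu-1$ is $\pm\xi_1\pm\xi_2\pm\xi_3$. The corresponding line meets the conic $p_2=0$ only at a point $(\pm1:\pm1:\pm1)$, where $\xi_1\xi_2\xi_3\neq0$. Hence
$$H\big/\big(T_2H+(T_7+1)H+(\nu-1)H\big)$$
is finite mod $3$, and so is finitely generated over $\Z_3$. On the other hand, the oldforms $f_0(3^iz)$ give $m-2$ independent classes in the cohomology of $\Gamma_0(3^m)$ that are killed by $T_2$ and $T_7+1$. Apply \eqref{cap} and \eqref{pm} to the representation induced from the matrices that are upper triangular mod $3^m$. By Frobenius reciprocity we obtain $m-2$ independent linear functionals on the quotient above. For large $m$ this is a contradiction, and the claim follows.

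\emph{Step 3: conclusion.} The ring $B=S[J]/(J^2+p_2)$ is a normal domain, and $\gr\bar H$ is a torsion-free $B$-module of rank one. The symbol of a Hecke operator commutes with $J$, so it equals $a+bJ$ with $a,b\in S^{\mathfrak S_4}$. In degrees at most $5$, the ring $S^{\mathfrak S_4}$ is spanned by $1,p_2,p_2^2,p_4$.

The form $f_0$ shows that $T_7+1$ has positive order. Subtracting multiples of $T_2,\dots,T_2^4$ from it, we obtain an operator $T'$ of order at least $4$ whose term of degree $4$ is $cp_4$. If $c=0$, then $T'$ has order at least $5$, and its term of degree $5$ is divisible by $J$. This would give $d\ge6$. So $c\ne0$. Finally $P(3)\equiv-1\pmod3$, and we add a multiple of $3$ to $P$ to arrange that $P(3)=8$.
\end{proof}

In particular $\mathbb T=\Z_3[[T_2,T_7+1]]=\Z_3[[T_2,T']]$, regarded as a power series ring, acts on $H$.

\subsection{Closed geodesics}
The group $G$ acts on binary quadratic forms $Q=[a,b,c]$ by $Q|g=(\det g)^{-1}Q\circ g$. It is transitive on the set $\cX$ of forms over $\Z_3$ of discriminant $-4$. Put
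$$Q_0=[1,0,1],\qquad\tau=\begin{pmatrix}1&-3\\3&1\end{pmatrix},\qquad r=\begin{pmatrix}1&-1\\1&1\end{pmatrix},\qquad\epsilon=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.$$
The stabilizer of $Q_0$ is $\langle r\rangle\times\cT$, where $\cT\cong\Z_3$ is generated by $\tau$. Also $Q_0|\epsilon=-Q_0$. The group $\mathcal W=\langle r,\epsilon\rangle$ is dihedral of order $8$. It acts on $\cT$, and on $\xi_3$, by the character $\psi_0$ with $\psi_0(r)=1$ and $\psi_0(\epsilon)=-1$.

Let $\mathcal D_k$ be the quotient of $\Z_3[[\cX]]\otimes\sgn^k$ by the relations $\{-Q\}=(-1)^{k-1}\{Q\}$, where $\{Q\}$ denotes a point mass. Set
$$M_k=H_1(\Gamma,\mathcal D_k).$$
This depends only on the parity of $k$. The module $\mathcal D_k$ is the summand of $\Z_3[[\cT\backslash G]]$ on which $\mathcal W$ acts by the character $\psi_k$ with $\psi_k(r)=(-1)^k$ and $\psi_k(\epsilon)=-1$.

Left multiplication by $\tau-1$ is injective on $\Z_3[[G]]$, with cokernel $\Z_3[[\cT\backslash G]]$. Since $H_0(\Gamma,\Z_3[[G]])=\Z_3$, we get an exact sequence
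\begin{equation}\label{seq}
0\to H/(\tau-1)H\to H_1(\Gamma,\Z_3[[\cT\backslash G]])\to\cT\to0.
\end{equation}
On the last term $T_p$ acts by $p+1$. Thus $\mathbb T$ acts on $M_k$. Let $M_k'$ be the $\psi_k$-part of the first term. Then $M_k=M_k'$ for odd $k$, while $M_k/M_k'\cong\Z_3$ for even $k$. We give $M_k'/3$ the filtration coming from $\bar H$.

\begin{lemma}\label{grM}
Let $s=\xi_1^2\xi_2^2$. Then $\gr(M_k'/3)$ is a module over the polynomial ring $\F_3[J,s]$, on which $T_2$ and $T'$ have symbols $\pm J$ and $\pm s$. For even $k$ it is the ideal $(J,s)$. For odd $k$ it is free on one generator of degree $2$.
\end{lemma}

\begin{proof}
The symbol $\xi_3$ of $\tau-1$ is injective on $\gr\bar H$. So the graded module of $\bar H/(\tau-1)\bar H$ is $S^3/(S\xi+\xi_3S^3)$. The map
$$u\longmapsto(\xi_1u_2-\xi_2u_1)+u_3J$$
identifies this with the ideal $(\xi_1,\xi_2,J)$ of $B/(\xi_3)$. It is $B$-linear and preserves degrees. It is $\mathcal W$-equivariant after twisting by $\psi_0$, with $\mathcal W$ fixing $J$.

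Now $\mathcal W$ acts on $\xi_1,\xi_2$ by all signed permutations. The invariants of $B/(\xi_3)$ are therefore $\F_3[J,s]$. The two eigenspaces for characters with $r\mapsto-1$ are free over this ring, on $\xi_1\xi_2$ and on $\xi_1^2-\xi_2^2$. Finally $p_4\equiv s\pmod{\xi_3}$.
\end{proof}

Let $Q$ be an integral form of positive discriminant $N\equiv2\pmod3$. Write $\gamma_Q\in\Gamma^+$ for its fundamental automorph, and put $Q^*=Q/\sqrt{-N/4}\in\cX$, with the root in $1+3\Z_3$. Then $\gamma_Q\otimes\{Q^*\}$ is a $1$-cycle. Suppose that $D,D'$ are discriminants of sign $(-1)^k$, that $D'$ is fundamental or $1$, and that $DD'\equiv2\pmod3$. Define
$$Z(D,D')=\sum_Q\chi_{D'}(Q)\,\gamma_Q\otimes\{Q^*\}\ \in M_k.$$
The sum is over the $\Gamma^+$-classes of forms of discriminant $DD'$. The genus character $\chi_{D'}(Q)$ equals $(\frac{D'}{n})$ if $Q$ represents some $n$ prime to $D'$, and is $0$ otherwise.

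Let $\cP_k$ be the $\Z_3$-module of homogeneous polynomials of degree $k-1$ in $a,b,c$. Integration pairs $M_k$ with $H^1(\Gamma,\cP_k\otimes\sgn^k)$. For a cocycle $e$ on $\Gamma^+$ with values in $\cP_k$, or in an extension of scalars, let $\langle\,\cdot\,,e\rangle$ be the pairing with this component of $e$ in \eqref{pm}. Conjugation by $\epsilon$ replaces $[a,b,c]$ by $[-a,b,-c]$, which multiplies $\chi_{D'}$ by $(-1)^k$. The other component of $e$ therefore contributes nothing to the following sum, and
\begin{equation}\label{pair}
\langle Z(D,D'),e\rangle=(-DD'/4)^{(1-k)/2}\sum_Q\chi_{D'}(Q)\,e(\gamma_Q)(Q).
\end{equation}
Finally, put
$$A_k(D,D')=\sum_{\substack{b^2-4ac=DD'\\ a>0>c}}\chi_{D'}([a,b,c])\,a^{k-1}.$$

\begin{proposition}\label{cyclic}
The class $Z=Z(D,D')$ is non-zero and generates $M_k$ over $\mathbb T$ in each of the following cases:
\begin{enumerate}
\item[(a)] $k$ is odd and $27\nmid A_5(D,D')$;
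\item[(b)] $k$ is even and $3\nmid A_2(D,D')$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first realize $A_k$ as a pairing. Let $\varphi(Q)=a^{k-1}-c^{k-1}$. To the oriented Farey edge $g(0,\infty)$, for $g\in\Gamma^+$, attach the polynomial $Q\mapsto\varphi(Q|g)$. Reversing the edge changes its sign. Summing over the edges crossed between a fixed triangle and its image under $\gamma$ defines a cocycle $c_k(\gamma)\in\cP_k$. The axis of $\gamma_Q$ crosses $g(0,\infty)$ exactly when $Q|g$ has $ac<0$, in a direction given by the sign of $a$. Using \eqref{pair} and the symmetry $[a,b,c]\mapsto[-c,b,-a]$, we get
$$\langle Z,c_k\rangle=\pm2(-DD'/4)^{(1-k)/2}A_k(D,D').$$
Moreover $G_1$ acts trivially on $\cP_k/3$. By Lemma~\ref{koszul} and \eqref{cap}, this implies that
\begin{equation}\label{div}
\text{the image of }\fn^{n-1}H\text{ in }M_k\text{ pairs with }c_k\text{ into }3^n\Z_3.
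\end{equation}

(a) Take $k=5$. By Lemma~\ref{grM}, $M_k$ is the image of $\fn H$, so $3M_k$ lies in the image of $\fn^2H$. If $Z$ vanished in $\gr_2(M_k/3)$, it would lie in the image of $\fn^2H$, and \eqref{div} would give $27\mid A_5$. So the symbol of $Z$ generates $\gr(M_k/3)$ over $\F_3[J,s]$. By completeness and Nakayama's lemma, $Z$ generates $M_k$.

(b) Take $k=2$. The pairing $\langle Z,c_2\rangle$ is a unit, whereas $M_k'+3M_k$ pairs into $3\Z_3$. So $Z$ generates $M_k/M_k'$. This quotient is killed by $T_2-3$ and by $T'$. Hence
$$Z_1=(T_2-3)Z,\qquad Z_4=T'Z$$
lie in $M_k'$. The space $H^1(\Gamma^+,\cP_2\otimes\Q_3)$ is spanned by the class of $E_4$, on which $T_2$ acts by $2^{-1}(1+2^3)$. Therefore $\langle Z_1,c_2\rangle=\frac32\langle Z,c_2\rangle$ has valuation $1$.

By \eqref{div}, $Z_1$ is non-zero in $\gr_1(M_k'/3)$, so its symbol is $\pm J$. Then $(T_2-3)Z_4=T'Z_1$ has symbol $\pm sJ$, and so $Z_4$ has symbol $\pm s$. By Lemma~\ref{grM}, $Z_1$ and $Z_4$ generate $M_k'$. Thus $Z$ generates $M_k$.
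\end{proof}

\subsection{Proof of part (i)}
For $D_0=1,5,-4,-11$ put $D'=5,1,-11,-4$ respectively. In each case $\chi_{D_0}=\chi_{D'}$ on forms of discriminant $D_0D'$. We have $A_2(5,1)=2$. Grouping the forms of discriminant $44$ according to $|b|=0,2,4,6$ gives
\begin{align*}
A_5(-11,-4)&=(1-11^4)+2(1-2^4+5^4-10^4)+2(1-7^4)+2(1-2^4)\\
&=-9\cdot4250.
\end{align*}
So $Z(D_0,D')$ generates $M_k$ by Proposition~\ref{cyclic}. We choose $t_D$ so that
\begin{equation}\label{tD}
Z(D,D')=t_D\big((-1)^kT_2,\,T_7+1\big)\,Z(D_0,D').
\end{equation}

Let $f\in S^+_{k+1/2}$ be an eigenform with real algebraic coefficients, and let $F$ be the corresponding eigenform of weight $2k$. Identify $\mathbb C$ with $\overline\Q_3$, and consider the Eichler--Shimura cocycle
$$e_F(\gamma)(Q)=\int_{z_0}^{\gamma z_0}F(z)Q(z,1)^{k-1}\,dz.$$
It takes values in the irreducible representation of $G$ spanned by the polynomials $Q\mapsto Q(z,1)^{k-1}$. Both of its components in \eqref{pm} are non-zero. By \eqref{cap}, each gives a $G$-map on $H$ whose image spans the target. Since evaluation at $Q_0$ is non-zero on this representation, the functional $\langle\,\cdot\,,e_F\rangle$ is non-zero on $M_k$.

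This functional is continuous. It is an eigenvector for $(-1)^kT_2$ and $T_7+1$, with the eigenvalues of $x$ and $y$ on $f$. Hence these eigenvalues have positive valuation, and $\langle Z(D_0,D'),e_F\rangle\ne0$.

Kohnen's formula \cite[Theorem 3]{K85} states that
$$\sum_Q\chi_{D'}(Q)\,e_F(\gamma_Q)(Q)=C_f\,a_{|D|}(f)\,a_{|D'|}(f),$$
where $C_f\ne0$ does not depend on $D$. Taking $D=D_0$ shows that $a_{|D_0|}(f)a_{|D'|}(f)\ne0$. Now pair \eqref{tD} with $e_F$, use \eqref{pair}, and divide by $C_fa_{|D'|}(f)$. This proves (i) for eigenforms, and the general case follows by linearity.

\subsection{Proof of part (ii)}
If $Z(D,D')$ also generates $M_k$, then $t_D$ is a unit, because $\mathbb T$ is local. We therefore check the conditions of Proposition~\ref{cyclic}.

Suppose that $D$ is fundamental and prime to $D'$. Hecke's Eisenstein series of weight $k$ for the genus character of $\Q(\sqrt{DD'})$ has constant term $\frac14L(1-k,\chi_D)L(1-k,\chi_{D'})$. The coefficient of $q$ in its restriction to the diagonal is $\pm A_k(D,D')$. For $k=2$ or $5$ this restriction is a multiple of $E_4$ or $E_{10}$. This gives Siegel's formulas \cite{Siegel}
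\begin{equation}\label{siegel}
\begin{aligned}
A_2(D,D')&=\pm60\,L(-1,\chi_D)L(-1,\chi_{D'}),\\
A_5(D,D')&=\pm66\,L(-4,\chi_D)L(-4,\chi_{D'}).
\end{aligned}
\end{equation}
We have $\zeta(-1)=-\frac1{12}$, $L(-4,\chi_{-4})=\frac52$ and $L(-4,\chi_{-11})=\frac{2550}{11}$.

We need two further facts. First, for the character $\chi$ of a real quadratic field, the $3$-adic $L$-function $L_3(s,\chi)$ is a power series over $\Z_3$ in $4^s-1$ \cite[Theorem 7.10]{Wash}.

Second, we need the Davenport--Heilbronn theorem with local conditions \cite[Theorem 8]{BST}. It expresses the density of cubic fields with prescribed completions as a product of local masses, a cubic algebra $E$ over $\Q_p$ having mass $1/(\operatorname{Disc}_p(E)\,\#\operatorname{Aut}E)$. Consider quadratic fields of a given sign, subject to finitely many local conditions. The theorem shows that the average number of cubic fields with the same discriminant is $\frac12$ in the imaginary case and $\frac16$ in the real case. In particular, at least half of the imaginary fields in such a family have class number prime to $3$.

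\emph{The case $D_0=5$.} Here $A_2(D,1)=\pm5L(-1,\chi_D)$, and
$$4L(-1,\chi_D)=L_3(-1,\chi_D)\equiv L_3(0,\chi_D)=h(-3D)\pmod3.$$
So $t_D$ is a unit for good $D$, and these have positive lower density.

\emph{The case $D_0=-4$.} For $11\nmid D$ we have $v(A_5(D,-11))=2+v(L(-4,\chi_D))$, and
$$82L(-4,\chi_D)=L_3(-4,\chi_{-3D})\equiv L_3(0,\chi_{-3D})=2L(0,\chi_D)\pmod3.$$
The right side is a unit when $3\nmid h(D)$, and we conclude as before.

\emph{The case $D_0=-11$.} Take $D$ odd. By \eqref{siegel} it suffices that $L(-4,\chi_D)$, or equivalently $L_3(-4,\chi_{-3D})$, have valuation $1$. Since $\chi_D(3)=1$, the function $L_3(s,\chi_{-3D})$ vanishes at $s=0$, and so is divisible by $4^s-1$. Our condition is therefore equivalent to $v(L_3(1,\chi_{-3D}))=1$.

Let $K=\Q(\sqrt{-3D})$, with fundamental unit $\varepsilon_K$. Its completion at $3$ is $K_3=\Q_3(\sqrt{-3})$. Let $U$ be the group of principal units of $K_3$ of norm $1$. The logarithm identifies $U/\mu_3$ with $3\sqrt{-3}\,\Z_3$. Consider the Galois group of the maximal abelian pro-$3$ extension of $K$ unramified outside $3$. Let $\mathcal G$ be its $(-1)$-eigenspace for $\operatorname{Gal}(K/\Q)$, divided by the image of $\mu_3\subset U$. By class field theory, $\mathcal G$ is an extension of the $3$-class group of $K$ by $3\sqrt{-3}\,\Z_3/\Z_3\log\varepsilon_K$. The class number formula \cite[Theorem 5.24]{Wash} reads
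$$L_3(1,\chi_{-3D})=\pm2h(-3D)\log\varepsilon_K/\sqrt{-3D}.$$
Hence $v(L_3(1,\chi_{-3D}))=1+v(\#\mathcal G)$, and we need $\mathcal G=0$.

If $\mathcal G\ne0$, there is a cubic field $L$ with quadratic resolvent $K$ that is not totally ramified at any $p\ne3$. The corresponding local character at $3$ factors through $U/\mu_3\cong\Z_3$. So $L\otimes\Q_3$ is either $\Q_3\times K_3$ or one particular non-Galois cubic field $E_0$.

As $D$ varies, the average number of $L$ of the first kind is $\frac16$. For the second kind, $\operatorname{Disc}L=\frac13\operatorname{Disc}_3(E_0)\operatorname{Disc}K$. The longer range of discriminants cancels the factor $\operatorname{Disc}_3$ in the mass. Since $\#\operatorname{Aut}E_0=1$ and $\#\operatorname{Aut}(\Q_3\times K_3)=2$, the average number of the second kind is $\frac13$. The total is $\frac12$, so $\mathcal G=0$ for at least half of these $D$. This completes the proof of Theorem~\ref{qexp}.

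\section{The remaining square class}\label{last}

\noindent By Lemma~\ref{red}, the class left out of Theorem~\ref{main} amounts to the reductions of cuspidal plus forms with $k$ even that are supported on $n\equiv1\pmod3$. Call this space $V$. It contains the lacunary form $\delta\equiv\theta(9z)-\theta(z)$, and one expects the multiples of $\delta$ to be its only lacunary elements. We can prove the following.

\begin{proposition}
Of any two lacunary elements of $V$, one is obtained from the other by applying a polynomial in $x$ and $y$.
\end{proposition}

\begin{proof}
The two forms generate a finite-dimensional $\F[x,y]$-module $\mathcal L$, and all of its elements are lacunary by \eqref{hecke}. By the Davenport--Heilbronn theorem, we may choose a fundamental $D>1$ with $D\equiv1\pmod3$, $5\nmid D$ and $3\nmid h(-3D)$, such that $a_D$ vanishes on $\mathcal L$.

The map to $\cT$ in \eqref{seq} sends $\gamma_Q\otimes\{Q_0|g\}$ to the $\cT$-component of $g\gamma_Qg^{-1}$. This is the same for all $Q$ of discriminant $5D$. As the genus character is non-trivial, we get $Z(D,5)\in M_2'$. By \eqref{siegel}, $A_2(D,5)=\pm24L(-1,\chi_D)$, which has valuation $1$. So \eqref{div} shows that $Z(D,5)$ has symbol $\pm J$.

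By the proof of Proposition~\ref{cyclic}(b), we may thus take $t_D=\alpha(T_2-3)+\beta T'$ with $\alpha,\beta\in\mathbb T$ and $\alpha$ a unit. Then $\F[[x,y]]/(t_D)$ is a discrete valuation ring.

By Theorem~\ref{qexp}(i), $a_1$ vanishes on the submodule $t_D\mathcal L$. The same identity then shows that every coefficient vanishes on it, so $t_D\mathcal L=0$. It also shows that an element of $V$ killed by $x$ and $y$ is determined by $a_1$. Hence $\mathcal L$ is a module of finite length over a discrete valuation ring, with socle of dimension at most one. The submodules of such a module form a chain.
\end{proof}

\end{document}
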